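\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{bigthm}{Theorem}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sd}{{\Sigma\Delta}}
\newcommand{\Fs}{F_{\mathrm{sob}}}

\title{$\Sigma\Delta$ Quantization of Gauss Weights and\\
a Construction of Spherical $t$-Designs with $1.63\,t^2$ Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bondarenko, Radchenko and Viazovska proved by a topological argument that
the two-sphere carries $t$-designs with $O(t^2)$ points. Their work leaves
open how to construct such designs and how small the constant can be. The
best explicit bound we know of is $54t^2$, whereas computations suggest
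that $(t+1)^2$ points, and even about $t^2/2$, are enough. In this paper we
show that for every $c>16/\pi^2=1.621\ldots$, all sufficiently large $t$ and
every $N\ge ct^2$, there is a well-separated $t$-design with exactly $N$
points, and that it can be computed by a deterministic algorithm with
polynomially many arithmetic operations. The points are first placed on
circles of latitude, whose populations are obtained by $\sd$ quantization
of the Gauss--Legendre weights. The remaining error is then removed with a
Sobolev dual frame. The conjectured constants $1$ and $1/2$ are not reached.
\end{abstract}

\section{Introduction}

Let $\mu$ be the normalized area measure on the unit sphere $S^2\subset\R^3$,
and let $\Pi_t$ be the space of real polynomials of degree at most $t$ on
$S^2$. Points $x_1,\dots,x_N\in S^2$ form a \emph{spherical $t$-design} if
\begin{equation}\label{design}
\frac1N\sum_{i=1}^N f(x_i)=\int f\,d\mu\qquad\text{for all }f\in\Pi_t .
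\end{equation}
The notion is due to Delsarte, Goethals and Seidel \cite{DGS}, who showed
that $N\ge t^2/4$ is necessary. Existence for every $t$ was proved by Seymour
and Zaslavsky \cite{SZ}. Korevaar and Meyers \cite{KM} gave a product
construction with $O(t^3)$ points and conjectured that $O(t^2)$ points
suffice. Their conjecture, and its analogue in every dimension, was proved by
Bondarenko, Radchenko and Viazovska \cite{BRV}, who later showed that the
points can be kept well separated \cite{BRV2}.

\subsection*{Size and construction of designs}

Two problems remain after \cite{BRV}. The first concerns the constant. A
configuration has $2N$ degrees of freedom and \eqref{design} consists of about
$t^2$ equations. On the basis of extensive computations, Hardin and Sloane
\cite{HS} conjectured that $N=(\frac12+o(1))t^2$ is attainable; see \cite{W}
for further evidence. A weaker conjecture, studied by Chen and Womersley
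\cite{CW}, is that $N=(t+1)^2$ is always attainable. It has been verified
with interval arithmetic for $t\le100$ \cite{CFL}. For unbounded $t$, the best
explicit result we are aware of is the recent bound $54t^2$ of Xu and Xu
\cite{XX}.

The second problem is to find the points. The proof in \cite{BRV} rests on
Brouwer degree theory and does not come with an efficient algorithm. Numerical
optimization works well in practice, but it has not been proved to succeed for
all large $t$. To our knowledge, no procedure has been shown to produce
designs with $O(t^2)$ points in polynomial time.

\subsection*{Quantization of quadrature weights}

It is easy to integrate $\Pi_t$ exactly if unequal weights are allowed: one
averages over circles of latitude through the Gauss--Legendre nodes, and
combines these averages with the Gauss weights $w_k$. To make all weights
equal, the $k$th circle should carry $Nw_k$ points. This number is not an
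integer, so we face a quantization problem with alphabet $\Z$.

We treat it with the method that G\"unt\"urk, Powell, Saab and Y\i lmaz
\cite{GPSY} developed for compressed sensing. There, a $\sd$ quantizer makes
the quantization error equal to $D^ru$, where $D$ is a difference operator and
$u$ is bounded. After a coarse recovery stage, a fine stage applies the
\emph{Sobolev dual} \cite{BLPY} of the relevant frame $E$. Its accuracy is
governed by $\sigma_{\min}(D^{-r}E)$ and not by $\sigma_{\min}(E)$. The
principle is to shape the error and to measure the frame in a norm that
matches the shaping.

For designs, the only available correction is to move the points. To first
order this adds a divergence to the counting measure. The rounding error
should therefore be shaped so that, as far as $\Pi_t$ can see, it is the
divergence of a small field. The matching frame consists of the gradients at
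the points, considered on the Sobolev space
\[
H:=\Big\{f\in\Pi_t:\int f\,d\mu=0\Big\},\qquad
\|f\|_H^2:=\int|\nabla f|^2\,d\mu .
\]

\subsection*{Contributions}

Throughout the paper $0<\gamma<1$ is fixed, $N$ is large, and
\begin{equation}\label{params}
n:=\Big\lfloor\frac\pi4\sqrt N\Big\rfloor,\qquad t:=\lfloor\gamma n\rfloor .
\end{equation}
Our first result concerns an explicit configuration on $n$ circles of
latitude, defined in Section \ref{rings}.

\begin{bigthm}\label{main1}
For all sufficiently large $N$, the points $x_1,\dots,x_N$ of \eqref{points}
have mutual distances at least $2.2/n$, and every $f\in H$ satisfies
\begin{equation}\label{twobounds}
\frac1N\sum_{i=1}^N|\nabla f(x_i)|^2\ge0.3\,\|f\|_H^2,
\qquad
\Big|\sum_{i=1}^Nf(x_i)\Big|\le0.265\,\|f\|_H .
\end{equation}
\end{bigthm}

The second sum is not divided by $N$. The error of the whole configuration is
thus smaller than what can result from displacing a single point by $1/n$, and
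this is why a perturbation argument can finish the job. The construction has
two stages:
\begin{enumerate}
\item {\bf Coarse placement:} quantize the Gauss weights with a $\sd$ scheme,
and put a regular polygon with the resulting number of vertices on each circle.
\item {\bf Fine correction:} repeatedly apply the Sobolev dual of the gradient
frame to the quadrature error, and move the points accordingly.
\end{enumerate}
This leads to our main result (see also Theorem \ref{main2_1}).

\begin{bigthm}\label{main2}
For every $c>16/\pi^2$ there is $t_0(c)$ with the following property. For all
integers $t'\ge t_0(c)$ and $N\ge c\,t'^2$, the two-stage procedure converges
to a spherical $t'$-design with exactly $N$ points, whose mutual distances are
at least $N^{-1/2}$. After $j$ steps of the second stage, every point is within
$(2/3)^j$ of its limit.
\end{bigthm}

For large strength, this solves the construction problem on $S^2$ and lowers
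the constant from $54$ to $1.63$. It does not prove the conjectures of
\cite{CW} and \cite{HS}, which we miss by factors of $1.63$ and $3.25$. We have
not computed $t_0(c)$, so we claim no improvement for small strength. The
designs have the following additional properties.
\begin{itemize}
\item They are {\bf computable}. Given the Gauss rule and the first few Bessel
values $J_1(j_k)$ used in \eqref{ek}, accuracy $\epsilon$ takes
$N^{O(1)}\log(1/\epsilon)$ arithmetic operations and evaluations of elementary
functions.
\item They are {\bf nearly explicit}. The Euclidean norm of the vector of all
displacements in the second stage is at most $0.6/n$.
\item They are {\bf stable sampling sets} for polynomials of the full degree
$t$ (Section \ref{extensions}).
\end{itemize}

Several ingredients besides \cite{GPSY,BLPY} have a history. Turning a Gauss
rule on an interval into an equal-weight rule, by rounding the weights and
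moving the nodes, goes back to Bernstein; see \cite{Ku}. Circles of latitude
with varying populations appear in the reduced Gaussian grids of meteorology
\cite{HoS} and in equal-area partitions \cite{L}, where the rounding error is
carried from one zone to the next. Spreading the zeros of a $\sd$ filter over
the signal band is standard in circuit design \cite{Sch}. Newton-type arguments
were used in \cite{CW,CFL} to certify designs near numerically computed
configurations. What is new here is a configuration for which such an argument
can be carried out for all large $t$.

Section \ref{background} collects the tools from quantization and frame
theory. In Section \ref{rings} we define the coarse configuration and prove
Theorem \ref{main1}. Section \ref{construction} analyzes the fine correction,
and Section \ref{extensions} contains some further remarks. The estimates for
the Gauss rule are proved in Appendix \ref{gauss}.

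\section{Background on $\sd$ quantization and Sobolev duals}\label{background}

Asymptotic notation refers to $N\to\infty$, and implied constants may depend
on $\gamma$. We will often use that $t+1\le n$ and $n^2/N\le\pi^2/16<0.617$.

\subsection*{$\sd$ quantization}

Let $h(z)=\sum_{j=0}^{2r}h_jz^j$ be a real polynomial with $h_0=1$, and let
$(S_k)$ be real numbers indexed by a finite interval $I\subset\Z$. The greedy
$\sd$ quantizer with filter $h$ sets $u_k=0$ for $k\notin I$ and computes, for
$k\in I$ in increasing order,
\begin{equation}\label{greedy}
Q_k:=\mathrm{round}\Big(S_k-\sum_{j=1}^{2r}h_ju_{k-j}\Big),\qquad
u_k:=S_k-\sum_{j=1}^{2r}h_ju_{k-j}-Q_k .
\end{equation}
Here $\mathrm{round}$ returns a nearest integer. Hence $\|u\|_\infty\le\frac12$
and $S-Q=h*u$ on $I$.

Our signal band will be $[-\gamma\pi,\gamma\pi]$, which may be almost the whole
spectrum. The usual filters $(1-z)^r$ are not small on such a band. We put
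$\beta:=\sin^2(\gamma\pi/2)<1$ and define $h$ by
\begin{equation}\label{filter}
h(e^{i\omega})=2\beta^re^{ir\omega}\,T_r\Big(1-\frac{1-\cos\omega}{\beta}\Big),
\end{equation}
where $T_r$ is the Chebyshev polynomial. Factoring $T_r$ shows that
$h(z)=\prod_{j=1}^r(1-2c_jz+z^2)$ with $c_j\in[-1,1]$. In particular $h_0=1$
and $\sum_j|h_j|\le4^r$.

\begin{lemma}\label{shaping}
Let $\psi$ be a trigonometric polynomial of degree at most $t$, and let
$(s_k)_{k\in\Z}$ be an arithmetic progression with step $\delta>0$, where
$t\delta\le\gamma\pi$. If $u$ is supported on at most $2\pi/\delta$ consecutive
integers, then
\[
\Big|\sum_{k\in\Z}(h*u)_k\big(\psi(s_k)-\psi(s_{k+1})\big)\Big|
\lesssim r^2\beta^r\,\|u\|_\infty\int_0^{2\pi}|\psi'| .
\]
\end{lemma}

\begin{proof}
Let $\Psi(s):=\sum_jh_j\psi(s+j\delta)$. The sum equals
$\sum_ku_k(\Psi(s_k)-\Psi(s_{k+1}))$, so its modulus is at most
$\|u\|_\infty\int_0^{2\pi}|\Psi'|$.

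For $|\omega|\le\gamma\pi$ the argument of $T_r$ in \eqref{filter} lies in
$[-1,1]$, where $|T_r|\le1$ and $|T_r'|\le r^2$. Extend
$\omega\mapsto h(e^{i\omega})$ from $[-\gamma\pi,\gamma\pi]$ to a continuous
function $\tilde h$ on $\R$ that is linear on the two adjacent unit intervals
and vanishes elsewhere. By Plancherel's theorem and the Cauchy--Schwarz
inequality, $\tilde h(\omega)=\int\phi(y)e^{iy\omega}dy$ with
\[
\|\phi\|_{L^1}\lesssim\|\tilde h\|_{L^2}+\|\tilde h'\|_{L^2}\lesssim r^2\beta^r .
\]
Since $t\delta\le\gamma\pi$, comparing Fourier coefficients gives
$\Psi(s)=\int\phi(y)\psi(s+y\delta)\,dy$. Therefore
$\int_0^{2\pi}|\Psi'|\le\|\phi\|_{L^1}\int_0^{2\pi}|\psi'|$.
\end{proof}

\subsection*{Sobolev duals}

Given $x_1,\dots,x_N\in S^2$, let $V$ be the orthogonal sum of the tangent
planes at these points. The analysis operator of the gradient frame is
\[
E:H\to V,\qquad Ef:=N^{-1/2}\big(\nabla f(x_i)\big)_{i=1}^N .
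\]
Adjoints and singular values are taken with respect to $\|\cdot\|_H$. In terms
of $L^2(\mu)$, this amounts to composing $E$ with $(-\Delta)^{-1/2}$, which
plays the role of $D^{-r}$ in \cite{GPSY}. If $E$ is injective, we define the
Sobolev dual $\Fs:=E(E^*E)^{-1}$. It satisfies
\begin{equation}\label{dual}
E^*\Fs=\mathrm{Id}_H,\qquad\|\Fs\|_{\mathrm{op}}=1/\sigma_{\min}(E).
\end{equation}

We use colatitude $\theta$ and longitude $\varphi$, and write
$g=\sum_mg_m(\theta)e^{im\varphi}$ for a function $g$ on $S^2$. The spherical
harmonics $Y_\ell^m(\theta)e^{im\varphi}$, $|m|\le\ell$, are normalized in
$L^2(\mu)$, whose norm is denoted by $\|\cdot\|_2$. At any point, the squared
moduli of the harmonics of degree $\ell$ sum to $2\ell+1$. Those of their
derivatives in a unit tangent direction sum to $(2\ell+1)\ell(\ell+1)/2$. By the
Cauchy--Schwarz inequality, all $g\in\Pi_t$ and $f\in H$ satisfy
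\begin{equation}\label{pointwise}
\|g\|_\infty\le n\|g\|_2,\qquad
\|\nabla g\|_\infty\le\frac{n^2}2\|g\|_2,\qquad
\|\nabla f\|_\infty\le\frac n{\sqrt2}\|f\|_H .
\end{equation}

\section{Frame and error bounds for quantized Gauss rules}\label{rings}

Let $\cos\alpha_k$, $0<\alpha_1<\dots<\alpha_n<\pi$, be the zeros of the
Legendre polynomial $P_n$, and let $w_k$ be the Gauss weights, normalized to
have sum $1$. Put
\[
\rho:=n+\tfrac12,\qquad K:=\lfloor n^{1/10}\rfloor,\qquad
r:=\lceil\sqrt{\log n}\,\rceil,\qquad k^*:=\min(k,n+1-k).
\]

Noise shaping is of no use on the circles closest to the poles, which carry
only a few points. The choice of $n$ in \eqref{params} is made so that on these
circles $Nw_k$ is almost an integer to begin with. If $j_k$ is the $k$th
positive zero of the Bessel function $J_0$, then $Nw_k$ tends to
$16/(\pi J_1(j_k))^2$, and the first of these limits are approximately $6.015$,
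$14.002$ and $22.001$. We define
\begin{equation}\label{ek}
e_k:=\frac{16}{\pi^2J_1(j_k)^2}-(8k-2),\qquad b:=\sum_{k=1}^Ke_k,\qquad
\kappa:=\frac{2b}N .
\end{equation}
To account for the excess mass $b$ at each pole, we dilate the Gauss rule:
\[
\xi_k=\cos\theta_k:=(1+\kappa)\cos\alpha_k,\qquad y_k:=(N+2b)w_k .
\]
Then $\theta_{n+1-k}=\pi-\theta_k$ and $y_{n+1-k}=y_k$, and every polynomial $p$
of degree less than $2n$ satisfies
\begin{equation}\label{exact}
\sum_{k=1}^ny_kp(\xi_k)=\frac N2\int_{-1-\kappa}^{1+\kappa}p(x)\,dx .
\end{equation}
We will need the following facts, in which $s_k:=(k-\frac14)\pi/\rho$.

\begin{prop}\label{gaussprop}
For all sufficiently large $N$ the angles $\theta_k\in(0,\pi)$ are well
defined, and:
\begin{itemize}
\item[\rm(i)] $|e_k|\le0.043$, $|b|\le0.05$, and
$\sum_{j>k}|e_j|\le0.009\,k^{-2}$ for all $k\ge1$.
\item[\rm(ii)] $y_k=8k-2+e_k+O(n^{-9/10})$ uniformly for $k\le K$.
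\item[\rm(iii)] $y_k=(8/\pi+o(1))\,n\sin\theta_k$ and
$\rho|\theta_k-s_k|=O(1/k^*)$ uniformly for $k^*>K$.
\item[\rm(iv)] $\rho|\theta_k-s_k|\le0.09$ for $1\le k\le n$.
\end{itemize}
\end{prop}

The proof uses only classical asymptotics and is deferred to Appendix
\ref{gauss}. By (i) we have $n^2|\kappa|\le0.062$. Since
$T_{2n}(1+|\kappa|)\le\cosh(2n\sqrt{2|\kappa|})\le1.26$, the extremal property
of Chebyshev polynomials gives
\begin{equation}\label{growth}
\max_{|x|\le1+|\kappa|}|p(x)|\le1.26\max_{|x|\le1}|p(x)|
\qquad\text{if }\deg p\le2n .
\end{equation}

We quantize the partial sums $S_k:=y_1+\dots+y_k-b$, $0\le k\le n$, which
satisfy $S_{n-k}=N-S_k$. For $0\le k\le K$ we set
\[
Q_k:=4k^2+2k,\qquad Q_{n-k}:=N-Q_k .
\]
On $I:=\{k:K<k<n-K\}$ we define $Q_k$ by \eqref{greedy} with the filter
\eqref{filter}. The error $U_k:=S_k-Q_k$ then satisfies
\begin{equation}\label{U}
\begin{aligned}
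&U_0=-b,\qquad U_n=b,\\
&|U_k|=|U_{n-k}|\le0.009\,k^{-2}+O(n^{-4/5})&&(1\le k\le K),\\
&U_k=(h*u)_k,\qquad|U_k|\le4^r=n^{o(1)}&&(k\in I).
\end{aligned}
\end{equation}
The second line holds because $U_k=-\sum_{k<j\le K}e_j+O(Kn^{-9/10})$ for
$k\le K$. The integers $q_k:=Q_k-Q_{k-1}=y_k-(U_k-U_{k-1})$ have sum $N$. By
Proposition \ref{gaussprop},
\begin{equation}\label{q}
q_k=8k^*-2\quad(k^*\le K),\qquad
q_k=(1+o(1))y_k=\Big(\frac8\pi+o(1)\Big)n\sin\theta_k\ge K\quad(k^*>K).
\end{equation}
The coarse configuration is
\begin{equation}\label{points}
\{x_1,\dots,x_N\}:=\big\{(\theta,\varphi)=(\theta_k,2\pi j/q_k):
1\le k\le n,\ 0\le j<q_k\big\}.
\end{equation}

\subsection{Lower bound for $\sigma_{\min}(E)$}

We first estimate the aliasing error
\[
A_{\theta,q}(g):=\sum_{j=0}^{q-1}g(\theta,2\pi j/q)-q\,g_0(\theta)
=q\sum_{a\ne0}g_{aq}(\theta)
\]
made when a circle is replaced by a regular $q$-gon. The bounds involve the
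function
\begin{equation}\label{B}
B(z):=\sum_{j\ge0}\frac{(z/2)^{2j}}{j!\,(j+1)!}
=\frac2\pi\int_{-1}^1\sqrt{1-x^2}\,e^{zx}dx
\le e^z\min\big(1,\ 0.798\,z^{-3/2}\big).
\end{equation}
The second bound follows from $1-x^2\le2(1-x)$ and $\sqrt{2/\pi}<0.798$.

\begin{lemma}\label{alias}
Let $\tau>0$ and $z\ge\max(3,\,2n\sin\theta\sinh\tau)$. For all $g\in\Pi_t$ and
$f\in H$,
\[
|A_{\theta,q}(g^2)|\le\frac{n^2q\,B(z)}{e^{q\tau}-1}\,\|g\|_2^2,
\qquad
|A_{\theta,q}(f)|\le\frac{q\sqrt{B(z)}}{\sinh q\tau}\,\|f\|_H .
\]
\end{lemma}

\begin{proof}
Put $v:=\sin^2\theta\sinh^2\tau$, so that $n^2v\le(z/2)^2$. The addition theorem
for two points of colatitude $\theta$, continued analytically to the longitude
difference $2i\tau$, reads
\begin{equation}\label{addition}
\sum_m|Y_\ell^m(\theta)|^2\cosh2m\tau=(2\ell+1)P_\ell(1+2v)
=(2\ell+1)\sum_{j\ge0}\frac{a_{\ell j}}{j!^2}v^j,
\end{equation}
where $a_{\ell j}:=\prod_{i=-j+1}^j(\ell+i)$. A telescoping sum gives
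\begin{equation}\label{telescope}
\sum_{\ell=0}^{n-1}(2\ell+1)a_{\ell j}=\frac n{j+1}\prod_{i=-j}^j(n+i)
\le\frac{n^{2j+2}}{j+1}.
\end{equation}

Let $\Lambda_m:=\sum_{\ell\le t}|Y_\ell^m(\theta)|^2$. By \eqref{addition} and
\eqref{telescope}, $\sum_m\Lambda_m\cosh2m\tau\le n^2B(z)$. Each single term of
this sum is at most $n^2B(z)/2$. For $m\ne0$ this is because
$\Lambda_m=\Lambda_{-m}$, and for $m=0$ because $\Lambda_0\le n^2$ and
$B(z)\ge1+z^2/8\ge2$. We have $|g_m(\theta)|^2\le\Lambda_m\|g_m\|_2^2$ and
$|g_m|=|g_{-m}|$. So for $\nu>0$ the Cauchy--Schwarz inequality yields
\[
|(g^2)_{\pm\nu}(\theta)|\le\sum_m|g_m(\theta)||g_{\nu-m}(\theta)|
\le e^{-\nu\tau}\sum_m|g_m(\theta)|^2\cosh2m\tau
\le\tfrac12e^{-\nu\tau}n^2B(z)\|g\|_2^2 .
\]
Summing over $\nu=q,2q,\dots$ proves the first bound.

For $j\ge1$ we have $a_{\ell j}\le\ell(\ell+1)a_{\ell,j-1}$. Subtracting the
case $\tau=0$ from \eqref{addition} and using \eqref{telescope}, we get
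\[
(\cosh2q\tau-1)\sum_{\ell=1}^t\sum_{|m|\ge q}\frac{|Y_\ell^m(\theta)|^2}{\ell(\ell+1)}
\le\sum_{j\ge1}\frac{(z/2)^{2j}}{j\cdot j!^2}\le2B(z).
\]
By the Cauchy--Schwarz inequality, $|A_{\theta,q}(f)|^2$ is at most
$q^2\|f\|_H^2$ times the double sum on the left. Since
$\cosh2q\tau-1=2\sinh^2q\tau$, the second bound follows.
\end{proof}

When $k^*\le K$ we will apply the lemma with the notation $s:=k^*-\frac14$. By
\eqref{q} and Proposition \ref{gaussprop}(iv),
\begin{equation}\label{polar}
q_k=8s,\qquad n\sin\theta_k\le\pi s+0.09 .
\end{equation}

\begin{thm}\label{frame}
For all sufficiently large $N$ and all $g\in\Pi_t$,
\begin{equation}\label{MZ}
\frac1N\sum_{i=1}^Ng(x_i)^2\ge0.3\,\|g\|_2^2 .
\end{equation}
Consequently $\sigma_{\min}(E)^2\ge0.3$.
\end{thm}

\begin{proof}
Let $\|g\|_2=1$ and write $(g^2)_0(\theta)=G(\cos\theta)$. Then $G$ is a
polynomial of degree at most $2t<2n$ with $\frac12\int_{-1}^1G=1$. By
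\eqref{pointwise}, $0\le G\le n^2$ on $[-1,1]$. We have
\[
\sum_ig(x_i)^2=\sum_kq_kG(\xi_k)+\sum_kA_{\theta_k,q_k}(g^2).
\]
Proposition \ref{gaussprop} and \eqref{q} give $q_k\ge0.99\,y_k$ for all $k$.
Hence, by \eqref{exact} and \eqref{growth},
\[
\frac1N\sum_kq_kG(\xi_k)\ge0.99\,(1-1.26\,n^2|\kappa|)\ge0.91 .
\]

For the aliasing terms we take $e^\tau=5/2$, so that $\sinh\tau=1.05$ and
$8\tau>7.33$. If $k^*>K$, then \eqref{q} allows $z=0.83\,q_k$. Such a circle
contributes $O(q_ke^{-0.08q_k})$ to $N^{-1}\sum_k|A_{\theta_k,q_k}(g^2)|$. As
$q_k\ge K$, these circles contribute $o(1)$ in total.

If $k^*\le K$, then \eqref{polar} allows $z=6.598s+0.189$. By \eqref{B},
$B(z)\le0.057\,s^{-3/2}e^{6.598s}$. Also $e^{q_k\tau}-1\ge0.995\,e^{7.33s}$,
because $q_k\ge6$. Therefore
\[
\frac1N|A_{\theta_k,q_k}(g^2)|
\le\frac{0.617\cdot8\cdot0.057}{0.995}\,s^{-1/2}e^{-0.732s}
\le0.283\,s^{-1/2}e^{-0.732s}.
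\]
We evaluate the terms $s=\frac34$ and $s=\frac74$ and bound the others by a
geometric series:
\[
\sum_{s=3/4,\,7/4,\dots}s^{-1/2}e^{-0.732s}
\le0.667+0.211+\frac{2.75^{-1/2}e^{-2.013}}{1-e^{-0.732}}<1.04 .
\]
The two polar regions thus contribute less than $2\cdot0.283\cdot1.04<0.59$.
The left side of \eqref{MZ} is at least $0.91-0.59-o(1)$, which proves
\eqref{MZ}.

Finally, the three components of $x\times\nabla f$ belong to $\Pi_t$, and their
squares add up to $|\nabla f|^2$. Applying \eqref{MZ} to each of them gives
$\|Ef\|^2\ge0.3\|f\|_H^2$.
\end{proof}

\subsection{Upper bound for the quadrature error}

\begin{thm}\label{error}
For all sufficiently large $N$ and all $f\in H$, we have
$|\sum_if(x_i)|\le0.265\,\|f\|_H$.
\end{thm}

\begin{proof}
Let $\|f\|_H=1$ and write $f_0(\theta)=\psi(\theta)=p(\cos\theta)$. Then
$\deg p\le t$ and $\int_{-1}^1p=0$. We insert $q_k=y_k-(U_k-U_{k-1})$, apply
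\eqref{exact}, and sum by parts. Since $N\kappa/2=b=U_n=-U_0$, the result is
\begin{equation}\label{split}
\begin{aligned}
\sum_if(x_i)={}&\sum_{k=1}^nA_{\theta_k,q_k}(f)
+b\big(p(\xi^+)-p(\xi_1)\big)+b\big(p(\xi^-)-p(\xi_n)\big)\\
&-\sum_{k=1}^{n-1}U_k\big(\psi(\theta_k)-\psi(\theta_{k+1})\big).
\end{aligned}
\end{equation}
Here $\xi^\pm$ lies between $\pm1$ and $\pm(1+\kappa)$, and comes from the mean
value theorem for integrals. We estimate the terms in four steps.

\emph{Step 1: aliasing.} Take $e^\tau=5$ in Lemma \ref{alias}, so that
$\sinh\tau=2.4$ and $8\tau>12.87$. For $k^*>K$ we may take $z=1.9\,q_k$. This
gives $|A_{\theta_k,q_k}(f)|=O(q_ke^{-0.6q_k})$, and these terms sum to $o(1)$.
For $k^*\le K$ we take $z=15.08s+0.432$. Then
$B(z)\le0.021\,s^{-3/2}e^{15.08s}$, and so
\[
|A_{\theta_k,q_k}(f)|\le2.32\,s^{1/4}e^{-5.33s}.
\]
The right side is less than $0.0397$ for $s=\frac34$, and its sum over
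$s=\frac74,\frac{11}4,\dots$ is less than $0.0003$. The first sum in
\eqref{split} is therefore at most $0.08+o(1)$ in modulus.

\emph{Step 2: the endpoint terms.} Write $p=\sum_{\ell=1}^tc_\ell\sqrt{2\ell+1}P_\ell$,
where $\sum\ell(\ell+1)c_\ell^2\le1$. On $[-1,1]$ we have
$|P_\ell'|\le\ell(\ell+1)/2$. So \eqref{telescope} with $j=1$ gives
\[
|p'|^2\le\frac14\sum_{\ell<n}(2\ell+1)\ell(\ell+1)\le\frac{n^4}8
\qquad\text{on }[-1,1].
\]
By Proposition \ref{gaussprop}(iv),
$|\xi^+-\xi_1|\le\theta_1^2/2+|\kappa|\le3.06/n^2$, and the same bound holds for
$|\xi^--\xi_n|$. With \eqref{growth}, the two endpoint terms together are at
most $2\cdot0.05\cdot1.26\cdot3.06/\sqrt8<0.137$.

\emph{Step 3: rounding near the poles.} Since
$\frac12\int_0^\pi\psi'^2\sin\theta\,d\theta\le1$, every measurable
$W\subset(0,\pi)$ satisfies
\begin{equation}\label{CS}
\int_W|\psi'|\le\Big(2\int_W\frac{d\theta}{\sin\theta}\Big)^{1/2}.
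\end{equation}
For $1\le k\le K$, Proposition \ref{gaussprop}(iv) gives
\[
\int_{\theta_k}^{\theta_{k+1}}\frac{d\theta}{\sin\theta}
\le(1+o(1))\log\frac{7\pi/4+0.09}{3\pi/4-0.09}<1 .
\]
By \eqref{U} and symmetry, the terms with $k\notin I$ in the last sum of
\eqref{split} contribute at most
$2\sqrt2\cdot0.009\cdot\pi^2/6+o(1)\le0.042+o(1)$.

\emph{Step 4: the $\sd$ error.} It remains to show that
\begin{equation}\label{bulk}
\sum_{k\in I}(h*u)_k\big(\psi(\theta_k)-\psi(\theta_{k+1})\big)=o(1).
\end{equation}
Only angles $\theta_k$ with $k^*>K$ occur here. The intervals between
$\theta_k$ and $s_k$ are disjoint, and by Proposition \ref{gaussprop}(iii) the
integral of $1/\sin\theta$ over the $k$th one is $O((k^*)^{-2})$. Thus
\eqref{CS} gives
\[
\sum_{k^*>K}|\psi(\theta_k)-\psi(s_k)|=O(K^{-1/2}).
\]
Replacing every $\theta_k$ by $s_k$ therefore changes the sum in \eqref{bulk} by
$O(4^rK^{-1/2})=o(1)$.

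Next we extend the sum to all $k\in\Z$. This adds only the $2r$ terms with
$n-K\le k<n-K+2r$. Since $r=o(K)$, each of them is $O(4^rK^{-1/2})$ by
\eqref{CS}, so the change is again $o(1)$.

Lemma \ref{shaping}, with $\delta=\pi/\rho$, bounds the resulting sum by a
constant times $r^2\beta^r\int_0^\pi|\psi'|$. We apply \eqref{CS} on
$[1/n,\pi-1/n]$, and the bound $|\psi'|\le n$ from \eqref{pointwise} on the rest
of $[0,\pi]$. This gives $\int_0^\pi|\psi'|=O(\sqrt{\log n})=O(r)$. As
$r^3\beta^r\to0$, \eqref{bulk} follows.

Adding the four contributions, we obtain
$|\sum_if(x_i)|\le0.08+0.137+0.042+o(1)\le0.265$.
\end{proof}

\begin{rem}
Rounding each $S_k$ to the nearest integer is first-order $\sd$ quantization of
the weights. With that rule, the estimate in Step 4 would only be
$O(\sqrt{\log n})$, which is too large for the fine correction. The filter
\eqref{filter} supplies the additional factor $r^2\beta^r$.
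\end{rem}

\section{Construction of spherical designs}\label{construction}

\subsection*{Coarse placement}

\begin{proof}[Proof of Theorem \ref{main1}]
The bounds \eqref{twobounds} are Theorems \ref{frame} and \ref{error}, so only
the separation is left. By Proposition \ref{gaussprop}(iv), consecutive
colatitudes differ by at least $(\pi-0.18)/\rho$. Points on different circles are
therefore at distance at least $2.2/n$. Since $q_k\ge6$, points on the $k$th
circle are at distance at least
$2\sin\theta_k\sin(\pi/q_k)\ge6\sin\theta_k/q_k$. The ratio $n\sin\theta_k/q_k$
equals $\pi/8+o(1)$ when $k^*>K$, and it is at least
$(\pi s-0.09)/(8s)-o(1)$ when $k^*\le K$. In both cases it exceeds $0.37$, and
$6\cdot0.37>2.2$.
\end{proof}

\subsection*{Fine correction}

For $v=(v_i)\in V$ we define displaced points $x_i(v)$, and a residual
$\Phi(v)\in H$, by
\[
x_i(v):=\frac{x_i+v_i/n}{|x_i+v_i/n|},\qquad
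\langle\Phi(v),f\rangle_H:=\frac n{\sqrt N}\sum_{i=1}^Nf(x_i(v))\quad(f\in H).
\]
The points $x_i(v)$ form a $t$-design if and only if $\Phi(v)=0$. The second
stage is the iteration
\begin{equation}\label{iteration}
v^{(0)}:=0,\qquad v^{(j+1)}:=v^{(j)}-\Fs\,\Phi(v^{(j)}).
\end{equation}
The matrix $\Fs$ is computed once. Each step evaluates fewer than $N$ spherical
harmonics at $N$ points and performs one matrix-vector multiplication. The
following is the detailed form of Theorem \ref{main2}.

\begin{thm}\label{main2_1}
Let $0<\gamma<1$, and let $n$ and $t$ be as in \eqref{params}. For all
sufficiently large $N$, the iteration \eqref{iteration} converges to some
$v^*\in V$, with $\|v^{(j)}-v^*\|\le0.6\,(2/3)^j$ for all $j\ge0$. The points
$x_i(v^*)$ form a spherical $t$-design, and their mutual distances are at least
$1/n$.
\end{thm}

\begin{proof}
By Theorem \ref{main1} and \eqref{dual},
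\[
\|\Fs\|_{\mathrm{op}}\le0.3^{-1/2}<1.83,\qquad
\|\Phi(0)\|_H\le\frac\pi4\cdot0.265<0.21 .
\]
The derivative of $\Phi$ at $0$ is $E^*$. Write $\Phi(v)=\Phi(0)+E^*v+R(v)$.

To estimate $R$, let $\|f\|_H=1$. On every great circle, the derivative of $f$
is a trigonometric polynomial of degree at most $t$, bounded by $n/\sqrt2$
according to \eqref{pointwise}. By Bernstein's inequality, the Hessian of $f$ on
$S^2$ has norm at most $tn/\sqrt2$. The map $w\mapsto(x_i+w)/|x_i+w|$ on the
tangent plane is $1$-Lipschitz, and its second derivative is bounded by an
absolute constant $C$. Hence the Hessian of $v_i\mapsto f(x_i(v))$ has norm at
most
\[
\frac1{n^2}\,(t+C)\,\frac n{\sqrt2}\le\frac1{\sqrt2}
\]
for large $N$. Consequently, for all $v,v'\in V$,
\begin{equation}\label{R}
\|R(v)-R(v')\|_H\le\frac n{\sqrt{2N}}\sum_i\frac{|v_i|+|v_i'|}2\,|v_i-v_i'|
\le0.28\,\big(\|v\|+\|v'\|\big)\|v-v'\| .
\end{equation}

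Consider $\mathcal T(v):=-\Fs(\Phi(0)+R(v))$ on the ball $\|v\|\le0.6$. By
\eqref{R} and $R(0)=0$,
\[
\|\mathcal T(v)\|\le1.83\,(0.21+0.28\cdot0.36)<0.6,
\]
and the Lipschitz constant of $\mathcal T$ is at most
$1.83\cdot0.28\cdot1.2<2/3$. So $\mathcal T$ has a fixed point $v^*$ in the ball,
and its iterates starting at $0$ converge to $v^*$ at the stated rate. These
iterates lie in the range of $E$, on which $\Fs E^*$ is the identity. They
therefore coincide with \eqref{iteration}.

Applying $E^*$ to $v^*=\mathcal T(v^*)$ and using \eqref{dual} gives
$\Phi(v^*)=0$. No point has moved by more than $0.6/n$, so the mutual distances
are at least $(2.2-1.2)/n=1/n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Choose $\gamma$ with $4/(\pi\sqrt c)<\gamma<1$. If $t'$ is large and
$N\ge c\,t'^2$, then $N$ is large and $t'\le\sqrt{N/c}\le\lfloor\gamma n\rfloor=t$.
The $t$-design of Theorem \ref{main2_1} is then a $t'$-design, and
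$1/n\ge N^{-1/2}$.
\end{proof}

\section{Remarks on extensions}\label{extensions}

\subsection{Stable sampling}

Every $t$-design reproduces the $L^2$ norm of polynomials of degree at most
$t/2$. Ours also control the norm up to degree $t$. Indeed, by \eqref{pointwise},
every $g\in\Pi_t$ satisfies
\[
\Big(\frac1N\sum_i|g(x_i(v^*))-g(x_i)|^2\Big)^{1/2}
\le\frac1{\sqrt N}\cdot\frac{n^2}2\cdot\frac{0.6}n\,\|g\|_2\le0.24\,\|g\|_2 .
\]
Together with \eqref{MZ}, this gives
\[
\frac1N\sum_ig(x_i(v^*))^2\ge0.09\,\|g\|_2^2\qquad(g\in\Pi_t).
\]
Any inequality of this kind requires $N\ge\dim\Pi_t=(t+1)^2$. Among designs that
satisfy one, our number of points is therefore optimal up to the factor $1.63$.

\subsection{Smaller constants}

The value $16/\pi^2$ is dictated by the poles. With $n$ circles, the $k$th
population is close to $a(k-\frac14)$ for small $k$, where $a=\pi^2N/(2n^2)$.
These numbers are integers when $a$ is a multiple of $4$, and we took $a=8$. The
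choice $a=4$ with $n\approx t$, and the choice $a=16$ with $n\approx t/2$, would
both give $N\approx8t^2/\pi^2<t^2$. Either would therefore settle the conjecture
of \cite{CW} for large $t$. Our proof covers neither. In the first case the
polygons have too few vertices for the proof of Theorem \ref{frame}. In the
second there are too few circles for $E$ to be injective on the functions of
$\theta$ alone.

\appendix
\section{Nodes and weights of the Gauss rule}\label{gauss}

We use three classical results. The first is the modulus and phase
representation $J_0=M\cos\vartheta$ \cite[\S10.18]{DLMF}. With
$\eta(x):=\pi xM(x)^2/2$, one has $\vartheta'=1/\eta$ and
$\vartheta(j_k)=(k-\frac12)\pi$, and $\vartheta(x)-x\to-\pi/4$ as $x\to\infty$.
Moreover,
\begin{equation}\label{eta}
\eta(x)=1-\frac1{8x^2}+\varepsilon(x),\qquad0\le\varepsilon(x)\le\frac{27}{128x^4}.
\end{equation}
The second is Bruns' inequality \cite[Theorem 6.21.2]{Sz},
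\begin{equation}\label{bruns}
(k-\tfrac12)\pi<\rho\alpha_k<k\pi .
\end{equation}
The third is the pair of asymptotic formulas
\begin{equation}\label{darboux}
\begin{aligned}
P_n(\cos\theta)&=\Big(\frac2{\pi n\sin\theta}\Big)^{1/2}
\Big[\cos(\rho\theta-\tfrac\pi4)+O\Big(\frac1{n\sin\theta}\Big)\Big],\\
\frac d{d\theta}P_n(\cos\theta)&=-\Big(\frac{2n}{\pi\sin\theta}\Big)^{1/2}
\Big[\sin(\rho\theta-\tfrac\pi4)+O\Big(\frac1{n\sin\theta}\Big)\Big],
\end{aligned}
\end{equation}
valid uniformly on $[1/n,\pi-1/n]$. They are \cite[Theorem 8.21.13]{Sz} applied
to $P_n$ and to $P_n'=\frac{n+1}2P_{n-1}^{(1,1)}$. We also recall that $1/w_k$
is the square of $\frac d{d\theta}P_n(\cos\theta)$ at $\theta=\alpha_k$.

\begin{proof}[Proof of Proposition \ref{gaussprop}]
(i) For $x\ge j_1>2.4$, \eqref{eta} gives $0\le1-\eta\le1/(8x^2)$ and
$1/\eta\le1.03$. Integrating $\vartheta'-1$ from $j_k$ to $\infty$, we find
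\begin{equation}\label{jk}
0\le j_k-(k-\tfrac14)\pi=\int_{j_k}^\infty\Big(\frac1\eta-1\Big)
\le\frac{1.03}{8j_k}<0.054 .
\end{equation}
Since $J_1(j_k)^2=M(j_k)^2\vartheta'(j_k)^2=2/(\pi j_k\eta(j_k))$, we have
$\frac\pi8e_k=j_k\eta(j_k)-(k-\frac14)\pi$. We insert \eqref{eta} and
\eqref{jk}, and use $1/\eta-1=(1-\eta)+(1-\eta)^2/\eta$. The terms of order
$1/j_k$ cancel, which leaves
\[
\frac\pi8\,e_k=j_k\varepsilon(j_k)-\int_{j_k}^\infty\varepsilon
+\int_{j_k}^\infty\frac{(1-\eta)^2}\eta .
\]
The right side lies between $-\frac9{128}j_k^{-3}$ and
$(\frac{27}{128}+\frac{1.03}{192})j_k^{-3}$. With \eqref{jk} this gives
$|e_k|\le0.018\,(k-\frac14)^{-3}$. By convexity,
$\sum_{j>k}(j-\frac14)^{-3}\le\frac12(k+\frac14)^{-2}$. All claims in (i) follow;
in particular $|b|\le0.018\,(\frac{64}{27}+0.32)<0.05$.

(ii) The Mehler--Dirichlet formula \cite[\S4.8]{Sz} can be written as
\[
P_n(\cos\theta)=\frac2\pi\int_0^1\frac{\cos\rho\theta x}{\sqrt{1-x^2}}
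\left(\frac{\theta^2(1-x^2)}{4\sin\frac{\theta(1+x)}2\,\sin\frac{\theta(1-x)}2}\right)^{1/2}dx .
\]
For small $\theta$, the last factor is $1+O(\theta^2)$ and its
$\theta$-derivative is $O(\theta)$, uniformly in $x$. Without this factor the
right side is $J_0(\rho\theta)$. So $\tilde P(z):=P_n(\cos(z/\rho))$ satisfies
\[
|\tilde P-J_0|+|\tilde P'-J_0'|=O(K^2/n^2)\qquad\text{on }[0,\pi K].
\]
The phase representation shows that $|J_0(z)|\gtrsim k^{-1/2}|z-j_k|$ on
$[(k-\frac12)\pi,k\pi]$ and that $|J_1(j_k)|\gtrsim k^{-1/2}$. By \eqref{bruns},
for $k\le K$ we obtain
\[
\rho\alpha_k=j_k+O(n^{-7/4}),\qquad
\tilde P'(\rho\alpha_k)^2=J_1(j_k)^2\big(1+O(1/n)\big).
\]
Now $y_k=(N+2b)/(\rho\tilde P'(\rho\alpha_k))^2$ and
$(N+2b)/\rho^2=16/\pi^2+O(1/n)$. Hence $y_k=(8k-2+e_k)(1+O(1/n))$, which proves
(ii). It also follows that $1-\cos\alpha_1=(j_1^2/2+o(1))/n^2>|\kappa|$, so the
angles $\theta_k$ are well defined.

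(iii) Let $k^*>K$. By \eqref{bruns}, $n\sin\alpha_k\gtrsim k^*$, and
$\rho\alpha_k-\pi/4$ is within $\pi/4$ of $(k-\frac12)\pi$. The first formula in
\eqref{darboux} gives $\rho\alpha_k=(k-\frac14)\pi+O(1/k^*)$. The second then
gives $w_k=\frac{\pi}{2n}\sin\alpha_k\,(1+O(1/k^*))$. Finally,
$\theta_k-\alpha_k=O(|\kappa|/\sin\alpha_k)=O(1/(nk^*))$, and (iii) follows.

(iv) By (iii) and symmetry, it suffices to treat $k\le K$. Expanding
$\cos\theta_k=(1+\kappa)\cos\alpha_k$, we get
\[
(\rho\theta_k)^2=(\rho\alpha_k)^2-2\kappa\rho^2+o(1)=j_k^2-\frac{\pi^2b}4+o(1).
\]
Since $\pi^2|b|/4<0.124$ and $j_k>2.4$, we have $|\rho\theta_k-j_k|\le0.027$ for
large $N$. Combining this with \eqref{jk} proves (iv).
\end{proof}

\begin{thebibliography}{99}

\bibitem{BLPY} J.~Blum, M.~Lammers, A.~M. Powell and \"O.~Y\i lmaz, Sobolev
duals in frame theory and sigma-delta quantization, \emph{J. Fourier Anal.
Appl.} 16 (2010), 365--381.

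\bibitem{BRV} A.~Bondarenko, D.~Radchenko and M.~Viazovska, Optimal asymptotic
bounds for spherical designs, \emph{Ann. of Math.} 178 (2013), 443--452.

\bibitem{BRV2} A.~Bondarenko, D.~Radchenko and M.~Viazovska, Well-separated
spherical designs, \emph{Constr. Approx.} 41 (2015), 93--112.

\bibitem{CFL} X.~Chen, A.~Frommer and B.~Lang, Computational existence proofs
for spherical $t$-designs, \emph{Numer. Math.} 117 (2011), 289--305.

\bibitem{CW} X.~Chen and R.~S. Womersley, Existence of solutions to systems of
underdetermined equations and spherical designs, \emph{SIAM J. Numer. Anal.} 44
(2006), 2326--2341.

\bibitem{DGS} P.~Delsarte, J.-M. Goethals and J.~J. Seidel, Spherical codes and
designs, \emph{Geom. Dedicata} 6 (1977), 363--388.

\bibitem{GPSY} C.~S. G\"unt\"urk, A.~Powell, R.~Saab and \"O.~Y\i lmaz, Sobolev
duals for random frames and $\Sigma\Delta$ quantization of compressed sensing
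measurements, arXiv:1002.0182 (2010).

\bibitem{HS} R.~H. Hardin and N.~J.~A. Sloane, McLaren's improved snub cube and
other new spherical designs in three dimensions, \emph{Discrete Comput. Geom.}
15 (1996), 429--441.

\bibitem{HoS} M.~Hortal and A.~J. Simmons, Use of reduced Gaussian grids in
spectral models, \emph{Mon. Weather Rev.} 119 (1991), 1057--1074.

\bibitem{KM} J.~Korevaar and J.~L.~H. Meyers, Spherical Faraday cage for the case
of equal point charges and Chebyshev-type quadrature on the sphere,
\emph{Integral Transform. Spec. Funct.} 1 (1993), 105--117.

\bibitem{Ku} A.~B.~J. Kuijlaars, The minimal number of nodes in Chebyshev type
quadrature formulas, \emph{Indag. Math.} 4 (1993), 339--362.

\bibitem{L} P.~Leopardi, A partition of the unit sphere into regions of equal
area and small diameter, \emph{Electron. Trans. Numer. Anal.} 25 (2006),
309--327.

\bibitem{DLMF} F.~W.~J. Olver et al. (eds.), \emph{NIST Handbook of Mathematical
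Functions}, Cambridge University Press, 2010.

\bibitem{Sch} R.~Schreier, An empirical study of high-order single-bit
delta-sigma modulators, \emph{IEEE Trans. Circuits Syst. II} 40 (1993), 461--466.

\bibitem{SZ} P.~D. Seymour and T.~Zaslavsky, Averaging sets: a generalization of
mean values and spherical designs, \emph{Adv. Math.} 52 (1984), 213--240.

\bibitem{Sz} G.~Szeg\H{o}, \emph{Orthogonal Polynomials}, 4th ed., American
Mathematical Society, 1975.

\bibitem{W} R.~S. Womersley, Efficient spherical designs with good geometric
properties, in \emph{Contemporary Computational Mathematics}, Springer, 2018,
1243--1285.

\bibitem{XX} Zhiqiang Xu and Zili Xu, Spherical $t$-designs on $\mathbb S^2$ with
$54t^2$ points, arXiv:2609.15016 (2026).

\end{thebibliography}

\end{document}
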